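# Deterministic Dynamic Expander Routing in Polylogarithmic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haeupler and Paramonov maintain routes of polylogarithmic congestion and dilation for changing demands in an expander that loses at most $m/\mathrm{polylog}\,n$ edges. Their algorithm is randomized, and its polylogarithmic update time is amortized. We give a deterministic algorithm with polylogarithmic worst-case update time. It also supports edge insertions and arbitrarily long update sequences, and its dependence on the conductance is optimal. We then remove the limit on edge changes by a reduction to static routing. With randomization, the worst-case time remains polylogarithmic on graphs with at least $n^{1+\varepsilon}$ edges. On all graphs we obtain, deterministically, polylogarithmic time per demand change and $n^{o(1)}$ time per edge change.

## 1. Introduction

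### The problem

Graphs are undirected loopless multigraphs on a fixed set $V$ of $n$ vertices, with between $1$ and $m_{\max}=n^{O(1)}$ edges. Edges have $O(\log n)$-bit names, and isolated vertices are allowed. The notation $\tilde O$ hides factors polylogarithmic in $n$.

Write $\mathrm{vol}(S)=\sum_{v\in S}\deg v$. For $0<\phi\le1$, a graph is a *$\phi$-expander* if, for all $S\subseteq V$,
$$|E(S,V\setminus S)|\ge\phi\min\{\mathrm{vol}(S),\mathrm{vol}(V\setminus S)\}.$$

A *demand* is a pair of distinct vertices. A multiset of demands is *feasible* if every vertex $v$ occurs in at most $\deg v$ of them. A *routing* connects each demand by a path. It has *quality* $\alpha$ if its congestion (maximum edge load) and dilation (maximum path length) are both at most $\alpha$. A *static router* computes a routing for any feasible demand set in a given $\phi$-expander.

In the dynamic problem we preprocess a graph $G_0=(V,E_0)$ and an initial demand set. An adaptive adversary then issues updates. An *update of size $k$* is a batch of $k$ insertions and deletions of edges and demands, of which $k_E$ concern edges. Initially and after each update, the graph is a $\phi$-expander and the demands are feasible. Nothing is promised in the middle of a batch. The algorithm must maintain an explicit routing.

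### Previous work

The best known result is by Haeupler and Paramonov [HP26a]. They assume polylogarithmic mixing time, polynomially many updates, no edge insertions, and at most $|E_0|/\log^c n$ edge deletions for a sufficiently large constant $c$. Their randomized algorithm has polylogarithmic quality and polylogarithmic amortized time, with high probability.

Haeupler and Roeyskoe [HR25] give a deterministic algorithm with worst-case guarantees, which prunes vertices as edges are deleted. Its congestion, update time and pruning rate have an overhead $n^{O(1/d)}$, where $d=O(\sqrt{\log n/\log\log n})$. Their work also covers constant-length routing, which we do not address. For a fixed strong expander, Draganić and Nenadov [DN24] maintain edge-disjoint paths in polynomial time per demand change.

### Results

**Theorem 1.** There is a deterministic algorithm with preprocessing time $|E_0|\,n^{o(1)}/\phi$ that maintains a routing of quality $\tilde O(1/\phi)$ under arbitrarily many updates. An update of size $k$ changes $\tilde O(k/\phi)$ paths. Its worst-case time is

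* **(a)** $\tilde O(k/\phi^2)$, if the current edge set $E$ always satisfies $|E\triangle E_0|\le\phi|E_0|/\log^c n$, where $c$ is an absolute constant;
* **(b)** $\tilde O(k/\phi^2)+k_E\,n^{o(1)}/\phi^2$, with no such restriction.

Mixing time $\tau$ implies conductance $\Omega(1/\tau)$. So part (a) makes the main theorem of [HP26a] deterministic and worst-case, and extends it to insertions and to unbounded sequences.

The quality, recourse and update time in (a) are optimal up to polylogarithmic factors. Attach a cycle of even length $\ell=\Theta(1/\phi)$ to a large constant-degree expander at one vertex, and pair up antipodal vertices of the cycle. Let two opposite edges of the cycle be absent in turn. The congestion and dilation are at least $\ell/2$, and each update forces $\ell/2$ paths of length $\ell/2$ to be rewritten.

**Theorem 2.** Fix $\varepsilon>0$, and suppose the graph always has at least $n^{1+\varepsilon}$ edges. With no other restriction on edge changes, a randomized algorithm maintains quality $\tilde O(\phi^{-2})$ in worst-case time $\tilde O(k\phi^{-4})$ per update. It succeeds with high probability over polynomially many updates, even if the adversary sees all past random choices.

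For $\phi=1/\mathrm{polylog}\,n$ the comparison is as follows.

| | Quality | Time per change | Deterministic | Edge changes |
|---|---|---|---|---|
| [HR25] | $n^{o(1)}$ | $n^{o(1)}$, worst case | yes | deletions, with pruning |
| [HP26a] | polylog | polylog, amortized | no | $m/\mathrm{polylog}$ deletions |
| Thm. 1(a) | polylog | polylog, worst case | yes | any number, staying within $m/\mathrm{polylog}$ edges of $G_0$ |
| Thm. 1(b) | polylog | polylog per demand, $n^{o(1)}$ per edge, worst case | yes | unrestricted |
| Thm. 2 | polylog | polylog, worst case | no | unrestricted, $m\ge n^{1+\varepsilon}$ |

We do not obtain polylogarithmic time for unrestricted edge changes in sparse graphs. The next theorem shows that this is equivalent to static expander routing with polylogarithmic quality in time $\tilde O(m)$, which to our knowledge is open.

**Theorem 3.**

* **(a)** Suppose a static router has quality $\alpha\ge1/\phi$ and time $\rho|E|$ on every graph that occurs. Then quality $\tilde O(\alpha)$ can be maintained under unrestricted updates, after $\tilde O((\alpha+\rho)|E_0|)$ preprocessing. An update changes $\tilde O(\alpha k)$ paths and takes worst-case time $\tilde O(\alpha^2k+\alpha\rho k_E)$. The reduction is deterministic.
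* **(b)** Suppose that for every $\phi=1/\mathrm{polylog}\,n$ there is a dynamic algorithm for unrestricted updates with quality $\tilde O(1)$, amortized time $\tilde O(1)$ per change, and preprocessing time $\mathrm{poly}(|E_0|,\log n)$. Then for every such $\phi$ there is a static router with quality $\tilde O(1)$ and time $\tilde O(|E|)$.

Finally, the expansion promise can be replaced by pruning. A *port* is a pair $(v,e)$ with $e$ incident to $v$.

**Corollary 4.** Let a $\phi$-expander with $m$ edges undergo up to $\phi^3m/\log^{c'}n$ arbitrary edge deletions, where $c'$ is an absolute constant. A deterministic algorithm retires $\tilde O(\phi^{-2})$ ports per deletion and routes any changing matching on the unretired ports with quality $\tilde O(1/\phi)$. A pair is dropped when one of its ports retires. Each operation takes worst-case time $\tilde O(\phi^{-4})$.

### Method and credit

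As in [HP26a], we embed a structured network once and repair damage by short walks into its intact part. Our network is a multibutterfly [Upf92], and we propagate faults as Leighton and Maggs do [LM92].

Worst-case time requires $\Theta(\log n)$ layers of repairs on top of one another. Losing even a constant factor per layer would be fatal, so we make every loss additive. Each port holds one spare path into the network for each future layer. A damaged port takes spares from undamaged ports and extends them. Paths are handed over rather than shared, so old congestion is never multiplied. Reserving slack for each layer is also central to the pruning algorithm of [MPS25].

Repairs run in the background on a dyadic schedule, in the spirit of [NSW17]. The output paths always come from $O(\log n)$ repairs. This is a deterministic counterpart of the temporal aggregation principle of [HP26b].

## 2. Conventions and cited facts

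Fix an integer $L=\Theta(\log n)$ with $2^L\ge8(L+1)m_{\max}$. We work with walks and count congestion with multiplicity. Loops are erased when a walk is output. A walk from or to a port means a walk from or to its vertex.

**Pinning.** We pin each demand endpoint to a port of its own. When an edge is deleted, the at most two endpoints pinned to it move to free ports of the same vertices. These exist by feasibility. From now on, a demand set $D$ is a set of disjoint ordered pairs of ports. An update of size $k$ inserts or deletes at most $4k$ such pairs. We call $(G,D)$ a *configuration*.

**Snapshots.** We simulate memory by a balanced search tree with path copying [DSST89]. An access costs $O(\log n)$ time, and a private copy of a whole data structure costs $O(1)$ time. Unreachable nodes are recycled by lazy reference counting.

We use four known results.

**Fact A** (explicit expanders; take powers of the graphs of [GG81]). For $0<\lambda\le1/2$ there is $d=\lambda^{-O(1)}$ with the following property. For every $s$, one can construct in time $2^s\mathrm{poly}(s,d)$ a $d$-regular multigraph on $2^s$ vertices, loops allowed, whose nontrivial normalized eigenvalues have absolute value at most $\lambda$.

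**Fact B** ([LR99]; stated in this form in [HR25]). Every feasible demand set in a $\phi$-expander has a fractional routing with congestion and path lengths at most $\mu=O(\phi^{-1}\log n)$.

**Fact C** ([HLS24], with their parameter $\epsilon$ tending to zero slowly). There is a deterministic fully dynamic $O(\log n)$-approximate shortest-path structure for graphs with polynomially bounded positive integer lengths. Initialization takes time $mn^{o(1)}$, an update takes time $n^{o(1)}$, and a simple path $P$ is reported in time $|P|n^{o(1)}$.

**Fact D** ([MPS25]; used only for Corollary 4). Let an $m$-edge $\phi$-expander undergo up to $\tilde\Omega(\phi m)$ edge deletions. A deterministic algorithm processes each deletion in time $\tilde O(\phi^{-2})$ and removes $\tilde O(\phi^{-2})$ vertices, so that the remaining graph is always an $\tilde\Omega(\phi)$-expander.

## 3. A network that survives $L$ batches of faults

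Let $h<L$. The *terminals* are the strings $z\in\{0,1\}^h$. The *nodes* are the triples $(j,z,a)$ with $0\le j\le h$, $z$ a terminal, and $a\in\{1,2,3,4\}$. The *entry* of $z$ is the node $(0,z,1)$. For a string $w$ of length at most $h$, define the block
$$B_w=\{(|w|,z,a): w\text{ is a prefix of }z\}.$$
Exactly $|B_w|/4$ terminals have prefix $w$.

For $|w|<h$ and $b\in\{0,1\}$, put on $B_{wb}$ the graph of Fact A with $\lambda=1/(8L)$, and fix a two-to-one map $\pi:B_w\to B_{wb}$. Give each $x\in B_w$ its $d$ *$b$-arcs*, leading to the neighbours of $\pi(x)$. These arcs form the network. All in-degrees and out-degrees are at most $2d=\tilde O(1)$.

If $U\subseteq B_{wb}$ and $|U|\le\theta|B_{wb}|/2$, then
$$\#\{x\in B_w:\text{at least }\theta d\text{ of the }b\text{-arcs of }x\text{ enter }U\}\le\frac{|U|}{8L^2\theta^2}.\tag{1}$$
To see this, let $A$ be the normalized adjacency matrix of the graph on $B_{wb}$. The vector $A\mathbf 1_U-(|U|/|B_{wb}|)\mathbf 1$ has squared norm at most $\lambda^2|U|$. Each coordinate where $A\mathbf 1_U\ge\theta$ contributes at least $\theta^2/4$ to this squared norm, and has two preimages under $\pi$.

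**One batch of faults.** Given a node set $F$, define sets $S_w\subseteq B_w$ in order of decreasing $|w|$. Call $w$ *heavy* if $|S_w|>|B_w|/(4L)$. The set $S_w$ consists of

* the nodes of $F\cap B_w$, and
* if $|w|<h$, each $x\in B_w$ that has at least $d/(2L)$ of its $b$-arcs entering $S_{wb}$, for some $b$ such that $wb$ is not heavy.

Let $S(F)=\bigcup_wS_w$. Let $Z(F)$ be the set of terminals that have a heavy prefix or whose entry lies in $S(F)$. Both sets depend on $F$ alone, so different batches do not interact.

**Lemma 5.** We have $|S(F)|\le2|F|$ and $|Z(F)|\le2(L+1)|F|$. Both sets can be computed in time $\tilde O(|F|)$.

*Proof.* By (1) with $\theta=1/(2L)$, a non-heavy $wb$ contributes at most $|S_{wb}|/2$ nodes to $S_w$. Summing gives $|S(F)|\le|F|+|S(F)|/2$. A heavy $w$ is a prefix of $|B_w|/4<L|S_w|$ terminals, so $|Z(F)|\le(L+1)|S(F)|$. To compute the sets, scan the incoming arcs of the nodes found at each depth, and then list the terminals below heavy strings. ∎

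**Lemma 6.** Let $F_1,\dots,F_r$ be node sets with $r\le L$. Put $S=\bigcup_iS(F_i)$ and $Z=\bigcup_iZ(F_i)$. Take $q$ disjoint pairs $(y,z)$ of terminals outside $Z$. Given membership access to $S$, in time $\tilde O(q)$ we can find for each pair a directed path from the entry of $y$ to $B_z$. The paths avoid $S$, and each node lies on at most $L$ of them.

*Proof.* We move one packet per pair through the network, one depth at a time. The invariant at depth $j$ is that each node holds at most $L$ packets, and a packet for $z$ lies in $B_w\setminus S$, where $w$ is the length-$j$ prefix of $z$. This holds at the entries.

Consider the packets that must move from $B_w$ to $B_{wb}$, assuming there are some. There are at most $|B_{wb}|/4$ of them, since destinations are distinct. The string $wb$ is a prefix of a terminal outside $Z$, so it is heavy for no $F_i$. Hence a node of $B_w\setminus S$ has fewer than $d/(2L)$ of its $b$-arcs entering each $S(F_i)$. At least $d/2$ of its $b$-arcs therefore avoid $S$.

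Proceed in phases. In a phase, each waiting packet in turn follows a $b$-arc to a node outside $S$ that has not yet been taken in this phase, if there is one. Suppose $u$ packets wait at the start, and let $U$ be the set of nodes taken. Then $|U|\le u\le|B_{wb}|/4$.

A packet that fails to move sits at a node with at least $d/2$ of its $b$-arcs entering $U$. By (1) with $\theta=1/2$, there are at most $u/(2L^2)$ such nodes. They hold at most $u/2$ packets. So there are at most $h+1\le L$ phases, and a node receives at most one packet in each. This restores the invariant. Each packet costs $\tilde O(1)$ time in total. ∎

## 4. Local flow

The next lemma is a variant of local push-relabel [HRW17, SW19] that controls path lengths.

**Lemma 7.** Let $G$ be a $\phi$-expander with $m$ edges, and let $R$ be a set of ports with $(L+1)|R|\le m$. In time $\tilde O(|R|/\phi)$ we can find $L$ walks from each port of $R$, ending at $L|R|$ distinct ports outside $R$. The walks have length at most $\ell_0=O(L/\phi)$ and congestion at most $\kappa_0=O(L^2/\phi)$.

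*Proof.* Each port of $R$ issues $L$ requests. A port is *free* if it is outside $R$ and is not assigned to a request. At most $(L+1)|R|\le m$ ports are ever non-free. We describe a phase that settles at least half of the $u$ remaining requests.

Let $C=\lceil2L/\phi\rceil$. Start with the zero antisymmetric flow $f$ and with all labels $\ell(v)=0$, stored implicitly. An oriented edge is *residual* if its flow is less than $C$. For each request in turn, grow a path from its vertex. At the current tip $v$, apply the first rule that is possible.

1. If $v$ has a free port, assign it to the request, push one unit along the path, and go to the next request.
2. If a residual edge $(v,w)$ has $\ell(w)=\ell(v)-1$, extend the path to $w$.
3. Increase $\ell(v)$ by one, and remove $v$ from the path unless it is the first vertex.

These rules preserve two invariants. A vertex with positive label has no free port. Every residual edge $(v,w)$ satisfies $\ell(v)\le\ell(w)+1$.

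*Labels stay small.* Let $V_j=\{v:\ell(v)\ge j\}$ and fix $j\ge1$. The first invariant gives $\mathrm{vol}(V_j)\le m$. Among the edges leaving $V_j$, let $x$ end at label $j-1$ and let $y$ end at lower labels. Expansion gives $x+y\ge\phi\,\mathrm{vol}(V_j)$.

By the second invariant, each of the $y$ edges carries $C$ units outwards. The net outflow is at most the number of requests in $V_j$, so $C(y-x)\le L\,\mathrm{vol}(V_j)$. Thus $y-x\le\phi\,\mathrm{vol}(V_j)/2$, and so $x\ge\phi\,\mathrm{vol}(V_j)/4$. It follows that
$$\mathrm{vol}(V_{j-1})\ge(1+\phi/4)\,\mathrm{vol}(V_j).$$
Labels are therefore always at most some $H=O(L/\phi)$, and every request gets a port.

*Time.* A pointer at each vertex skips each non-free port once per phase. Edges are scanned only at vertices with no free port, and these have total volume at most $(L+1)|R|$. An edge rejected by rule 2 at $v$ stays unusable until $\ell(v)$ increases. Indeed, labels only grow, and $(v,w)$ can become residual only when $\ell(w)=\ell(v)+1$. So one scan per label value suffices. Rule 3 is applied at most $H(L+1)|R|$ times, and rule 2 at most $uH$ more times than that. The phase takes time $\tilde O(|R|/\phi)$.

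*Walks.* The final flow is integral and satisfies $\sum_e|f(e)|\le uH$. Decompose it into $u$ walks that match the requests to the newly assigned ports, discarding any leftover circulation. At least half of the walks have length at most $2H$. Keep these, and free the ports at which the others end.

There are at most $L$ phases, and each adds congestion at most $C$. ∎

## 5. Repairs with additive loss

Fix a static router of quality $\alpha\ge1/\phi$ and time $\rho$ per edge.

**Bases.** A *base* for a $\phi$-expander $G_*$ with $m_*$ edges is built as follows. Take the network of Section 3, where $2^h$ is the least power of two that is at least $2m_*(L+1)$. Then $h<L$. Distribute the terminals so that each port of $G_*$ receives between $L+1$ and $2(L+1)$ of them. The *home* of a terminal $z$, and of all nodes $(j,z,a)$, is the vertex of its port.

Each port accounts for $\tilde O(1)$ arc ends. Greedy edge colouring therefore splits the arcs into $\tilde O(1)$ feasible demand sets, and we route each with the static router. Arcs whose ends have the same home need no routing. Every arc now has a *wire*, a walk in $G_*$ between the homes of its ends. Wires have length at most $\alpha$ and congestion at most $\kappa_w=\tilde O(\alpha)$. For each edge we list the wires that use it. The construction takes time $\tilde O((\alpha+\rho)m_*)$.

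**States.** Put $\kappa_1=L(\kappa_0+\kappa_w)=\tilde O(\alpha)$. For $0\le r\le L$, a *state of age $r$* for a configuration $(G,D)$ consists of a base and the following data.

* **(S1) Faults.** There are node sets $F_1,\dots,F_r$. Every arc whose wire is not contained in $G$ has its tail in some $F_i$. We store $S=\bigcup_i S(F_i)$ and $Z=\bigcup_i Z(F_i)$.
* **(S2) Leads.** A *lead* of a port is a terminal outside $Z$ together with a walk in $G$ from the port to that terminal's home. Each port of $G$ holds leads with distinct indices from $\{0,\dots,L\}$, including index $0$ and every index greater than $r$. No two leads have the same terminal. Leads have length at most $r\ell_0$ and total congestion at most $r\kappa_0$.
* **(S3) Routes.** Each demand has a *route*, a walk in $G$ between its ports of length at most $2L\ell_0+L\alpha$. The routes have congestion at most $r\kappa_1$.

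We index leads and routes by the edges they use, and leads also by their terminals. A base yields a state of age $0$ for $(G_*,\emptyset)$: give each port $L+1$ of its own terminals, with empty walks. We store this state with the base.

**Lemma 8.** There is $\gamma=1/(\alpha\,\mathrm{polylog}\,n)\le1$ with the following property. Suppose we have a state of age $r<L$ for $(G,D)$, and let $(G',D')$ be a configuration in which $G'$ is a $\phi$-expander. Suppose we are given the differences $E\triangle E'$ and $D\triangle D'$, of sizes $p$ and $q$, and that $p\le\gamma|E'|$.

Then we can compute a state of age $r+1$ for $(G',D')$ in time $\tilde O(1+\alpha^2p+\alpha q)$. It has $\tilde O(\alpha p+q)$ new routes, which have congestion at most $\kappa_1$. All its other routes are inherited.

*Proof.* **Faults.** Let $F_{r+1}$ be the set of tails of arcs whose wires use an edge of $E\setminus E'$. Then $|F_{r+1}|\le\kappa_wp$. Update $S$ and $Z$ by Lemma 5. A wire that is not contained in $G'$ either was not contained in $G$ or uses an edge of $E\setminus E'$. So (S1) holds.

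**Leads.** Call a lead *broken* if it uses an edge of $E\setminus E'$ or its terminal lies in $Z(F_{r+1})$. Let $R$ be the set of ports of $G'$ that are new or hold a broken lead. By (S2) and Lemma 5,
$$|R|\le\bigl(2+L\kappa_0+2(L+1)\kappa_w\bigr)p.$$
Define $\gamma$ by $1/\gamma=(L+1)\bigl(2+L\kappa_0+2(L+1)\kappa_w\bigr)=\tilde O(\alpha)$. Then $(L+1)|R|\le|E'|$.

Discard all leads of the ports in $R$ and of the ports that have disappeared. Apply Lemma 7 to $G'$ and $R$. Each resulting walk goes from a port $x\in R$ to its own port $y\notin R$. The port $y$ holds an unbroken lead of index $r+1$. Take this lead from $y$, prepend the walk, and give it to $x$.

Each $x\in R$ receives $L$ leads. It needs only the $L-r$ indices $0,r+2,\dots,L$, and it discards the surplus. Ports outside $R$ lose at most index $r+1$. Each old lead is used at most once, so terminals stay distinct, lengths grow by at most $\ell_0$, and congestion grows by at most $\kappa_0$. Thus (S2) holds.

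**Routes.** Discard the routes of $D\setminus D'$ and the routes that use an edge of $E\setminus E'$. At most $q+L\kappa_1p$ demands of $D'$ now lack a route. Map the ports of these demands to the terminals of their index-$0$ leads. This gives disjoint pairs of terminals outside $Z$, which we connect by Lemma 6.

The network paths avoid $S\supseteq\bigcup_iF_i$, so by (S1) their wires lie in $G'$. The new route of a demand consists of its first lead, then these wires, then its second lead reversed. It has length at most $2L\ell_0+L\alpha$. Each lead is used at most once and each wire at most $L$ times, so the new routes have congestion at most $L\kappa_0+L\kappa_w=\kappa_1$. Routes are stored as separate copies, so inherited routes are unaffected by changes to leads. Thus (S3) holds.

We handled $\tilde O(\alpha p+q)$ leads and routes, each of length $\tilde O(\alpha)$. Together with Lemmas 5–7, this gives the time bound. ∎

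## 6. Worst-case time and recourse

**Proposition 9.** Suppose we start with a base for $G_0$. Suppose that with each update, leading to edge set $E$, we are handed a base for some graph $(V,E_*)$ and a snapshot of $E\triangle E_*$, where $|E\triangle E_*|\le\gamma|E|$.

Then, after $\tilde O(\alpha|E_0|)$ preprocessing, we can deterministically maintain a routing of quality $\tilde O(\alpha)$. An update of size $k$ changes $\tilde O(\alpha k)$ paths and takes worst-case time $\tilde O(\alpha^2k)$.

*Proof.* An update of size $k$ occupies $k$ consecutive *ticks*, and we spend $\tilde O(\alpha^2)$ time per tick. For a tick $t\ge1$, let $e(t)$ be the last tick of the update containing $t$. Let $X_{e(t)}$ be the configuration after that update. It is already known at tick $t$. For $t\le0$, put $e(t)=t$ and let $X_t$ be the initial configuration.

**Jobs.** For each level $0\le i<L$ and each integer $a\ge0$ there is a job $(i,a)$, with
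$$\text{interval }[\,a2^i,(a+1)2^i)\qquad\text{and start }s=(a-2)2^i+2.$$
The job is *skipped* if $e(s)\ge(a+1)2^i$. Otherwise it computes a state for $X_{e(s)}$ during the $2^i$ ticks $s,\dots,(a-1)2^i+1$, working on private snapshots. At most one job per level runs at any tick.

Let $m$ be the number of edges of $X_{e(s)}$. There are two cases.

* If $6\cdot2^i>\gamma m$, the job is a *root*. It applies Lemma 8 to the age-$0$ state of the base supplied with $X_{e(s)}$. Here $p\le\gamma m<6\cdot2^i$ and $q\le m=\tilde O(\alpha2^i)$. Every unskipped job at level $L-1$ is a root.
* Otherwise, it applies Lemma 8 to the state of its *parent* $(i+1,a')$, where $a'=\lfloor a/2\rfloor$.

We check that the second case is well defined. The parent finishes by tick $(a'-1)2^{i+1}+1<s$. Its start $s'$ satisfies $(a-5)2^i<s'<s$. Hence
$$(a-5)2^i<e(s')\le e(s)<(a+1)2^i\le(a'+1)2^{i+1}.$$
So the parent is not skipped, and fewer than $6\cdot2^i$ ticks separate the two configurations. We read their difference from the log of updates. It has $p\le6\cdot2^i\le\gamma m$ and $q=O(2^i)$. By downward induction, a level-$i$ state has age at most $L-i$, so the age condition of Lemma 8 also holds.

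In both cases the job takes time $\tilde O(\alpha^22^i)$, which we spread evenly over its ticks. It creates $\tilde O(\alpha2^i)$ routes, and we call it their *author*.

At most two jobs per level have start $s\le0$. We run these during preprocessing, from the top level down. They have $p=0$, so they cost $\tilde O(\alpha|E_0|)$ in total.

If $t=0$ or $t$ is the last tick of an update, job $(0,t)$ is not skipped and delivers a state for $X_t$ at tick $t$. Each route in this state was authored by $(0,t)$ or one of its ancestors. The author's interval therefore contains $t$.

**The output.** Consecutive states can differ in many routes, so we keep a separate output routing. To *refresh* a demand at the end $t$ of an update, we copy its route from the state of $(0,t)$. Initially all demands are refreshed.

Split the list of demands whose routes job $(i,a)$ authored into $2^i$ parts of size $\tilde O(\alpha)$. One part falls *due* at each tick of $[(a+1)2^i,(a+2)2^i)$, after which the job is forgotten. At the end of each update, remove the paths of deleted demands and refresh

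1. the new demands;
2. the demands whose output path lost an edge;
3. the existing demands in the parts that fell due during this update.

The output is then a valid routing of dilation $\tilde O(\alpha)$.

We claim that after an update ending at tick $t$, the author $(i,a)$ of every output path satisfies
$$a2^i\le t<(a+2)2^i.$$
The path was copied at some tick $t'\le t$ in the author's interval, which gives the first inequality. If the second failed, the demand would have fallen due after $t'$ and no later than $t$. It would then have been refreshed after $t'$, a contradiction.

So there are at most two authors per level. By Lemma 8, the output has congestion at most $2L\kappa_1=\tilde O(\alpha)$. Applied before an update, this bound limits item 2 to $\tilde O(\alpha k)$ demands. Items 1 and 3 also involve $\tilde O(\alpha k)$ demands, and each refresh takes time $\tilde O(\alpha)$.

Finally, only $O(L)$ jobs, the last $O(2^L)$ log entries and the last $O(L)$ bits of the clock are needed at any time. So the length of the update sequence is irrelevant. ∎

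### Proof of Theorem 3

**(a)** We supply the bases required by Proposition 9. At all times one base is *published*, and another is being built for the graph as it was at the last publication. We maintain the difference between the current edge set and each of these two graphs. Initially we publish a base for $G_0$.

Consider an update with $k_E$ edge changes that leads to a graph with $m$ edges. Before running its ticks, do the following.

* If $k_E>\gamma m/8$, abandon the current build. Construct a base for the new graph at once and publish it.
* Otherwise, let $m'$ be the number of edges of the graph whose base is being built. Perform a fraction $8k_E/(\gamma m')$ of that build, and publish the base if it is finished.

Both cases cost $\tilde O((\alpha+\rho)k_E/\gamma)=\tilde O((\alpha^2+\alpha\rho)k_E)$.

After this step, let the published graph, the graph under construction and the current graph have $m_*$, $m'$ and $m$ edges. Let $\sigma$ be the number of edge changes since the published graph was current.

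At most $\gamma m_*/8+\gamma m'/8$ of these changes occurred up to publication. The second term accounts for the update that finished the build. Fewer than $\gamma m'/8$ have occurred since. As $m_*,m'\le m+\sigma$, we get
$$\sigma\le\tfrac38\gamma(m+\sigma).$$
Since $\gamma\le1$, this gives $\sigma\le\gamma m$, and Proposition 9 applies.

**(b)** Let $G$ be a $\phi$-expander with a feasible demand set. Add a new vertex $o$. Starting from a single edge, insert a star with $\deg_G v$ parallel edges from $o$ to each $v$. Then insert the edges of $G$, delete the star, and insert the demands. After these $O(|E|)$ changes, the dynamic algorithm holds the desired routing.

It remains to check that every intermediate graph is a $\phi/3$-expander. Consider a cut, let $S$ be the side without $o$, and put $T=V\setminus S$. Until the deletions begin, star edges account for at least half the volume of $S$, and all of them cross the cut.

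During the deletions, let $x$ be the number of remaining star edges at $S$. The cut has at least $x+\phi\min\{\mathrm{vol}_G(S),\mathrm{vol}_G(T)\}$ edges. Its two sides have volumes at most $2\,\mathrm{vol}_G(S)$ and $3\,\mathrm{vol}_G(T)+x$. The claim follows. ∎

## 7. Two static routers

The first router combines the standard exponential-weights method [AAFPW97] with Fact C.

**Lemma 10.** There is a deterministic static router with quality $\tilde O(1/\phi)$ and time $mn^{o(1)}/\phi$.

*Proof.* We route at least half of the $u\le m$ remaining demands, and repeat $O(\log n)$ times.

Let $\mu$ be as in Fact B, let $\beta=O(\log n)$ be the approximation factor of our shortest paths, and put $b=\lceil4\beta\mu\rceil$. Give edge $e$ weight $w_e=2^{\mathrm{load}(e)/b}$ and length $w_e+m/u$, where loads start at zero. Route the demands one at a time along $\beta$-approximate shortest simple paths.

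Consider any prefix of this process, and let $W=\sum_ew_e$ at its end. Lengths only grow. Comparing with the fractional routing of Fact B, the lengths of the chosen paths, measured when they were chosen, sum to at most $\beta\mu(W+m)$. Since $2^{1/b}-1\le1/b$,
$$W-m\le\beta\mu(W+m)/b\le(W+m)/4.$$
Hence $W\le2m$, and every load is at most $b\log_2(2m)$. Each edge has length at least $m/u$, so the paths have at most $3\beta\mu u$ edges in total. Keep the paths with at most $6\beta\mu$ edges. They are at least half of all the paths.

To find the paths, use Fact C with the integer lengths $2^{\lfloor\mathrm{load}(e)/b\rfloor}+\lceil m/u\rceil$, subdividing parallel edges. These lengths are within a factor $2$ of the true ones and are polynomially bounded. Each changes $O(\log n)$ times. The total time is $mn^{o(1)}/\phi$. ∎

The second router adapts the random hierarchies of [GKS17, GL18]. In a dense graph, constantly many levels suffice.

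**Lemma 11.** Fix $\varepsilon>0$. On graphs with $m\ge n^{1+\varepsilon}$ edges, there is a randomized static router with quality $\tilde O(\phi^{-2})$ and time $\tilde O(m\phi^{-2})$. Its failure probability is at most $n^{-C}$ for any desired constant $C$.

*Proof.* We may assume that $n$ is large.

**Hubs.** Let $g=\lfloor m/n\rfloor\ge n^\varepsilon/2$. Cut the ports at each vertex into groups of size $g$. Fewer than $ng\le m$ ports are left over, so there are at least $n$ groups. Keep $M$ of them as *hubs*, where $M\in(n/2,n]$ is a power of two. The hubs contain at least one eighth of all ports.

Name the hubs by the strings of $\log_2M$ bits. Cut the names into $r=O(1)$ digits, each with at most $2n^{\varepsilon/2}$ values. The *$i$-block* of a hub is the set of hubs that share its first $i$ digits.

**Samples.** To *sample* from a vertex, run a lazy random walk for $\tau=O(\phi^{-2}\log n)$ steps and choose a random port at its end. Repeat, at most $O(\log n)$ times, until this port lies in a hub, and keep the successful walk. By the standard conductance bound on mixing, the hub reached is uniform up to an arbitrarily small inverse-polynomial error. We absorb these errors into the failure probability and treat the hubs reached as independent and uniform.

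Put $N_i=8g\cdot4^{r-i}$. Draw $N_0$ samples from each hub and one from each demand endpoint. Every vertex $v$ starts $O(\deg v\cdot\log n)$ walks. By stationarity, each edge has expected load $O(\tau\log n)$. Each walk contributes at most $\tau$ to a load, so by Chernoff bounds all samples together have congestion $O(\tau\log n)$ with high probability.

**Travellers.** A *traveller* is a walk ending at a hub, together with a target hub. The samples of a hub $x$ are travellers with target $x$, called the *links* of $x$. For a demand $(s,t)$, the sample from $s$ is a traveller whose target is the hub reached from $t$. With high probability each hub is the target of at most $8g$ demands, since the mean is at most $m/M\le4g$. Condition on these targets.

We maintain the following invariant at stage $i=0,\dots,r$. Each hub has $N_i$ links. Given everything revealed so far, the ends of all travellers are independent, and each is uniform in the $i$-block of its target. This holds for $i=0$.

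To pass to stage $i+1$, each hub turns three quarters of its links into *ferries*, which stop being travellers. Reveal the ends of the remaining travellers, but only digit $i+1$ of the end of each ferry. Consider a traveller that ends at hub $w$ and whose target has digit $i+1$ equal to $c$. Extend it by an unused ferry of $w$ whose revealed digit is $c$.

Let $K$ be the number of values of this digit. For fixed $(w,c)$, the number of available ferries is binomial with mean $3N_i/(4K)$. The number of travellers that need one is a sum of independent indicators, with mean at most
$$(N_i/4+8g)/K\le N_i/(2K).$$
Since $N_i/K=n^{\Omega(\varepsilon)}$, with high probability the supply suffices for every $(w,c)$.

The assignment of ferries uses only revealed information. So the new ends are independent and uniform in the correct $(i+1)$-blocks, and the invariant is restored.

At stage $r$, every traveller ends at its target. Route $(s,t)$ by its traveller followed by the reversed sample from $t$. This walk has length at most $(2^r+1)\tau$. Each sample is used at most once over all routes, so the congestion is $O(\tau\log n)$. The total time is $\tilde O(m\tau)$. ∎

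## 8. Proofs of the remaining results

**Theorem 1.** Use Lemma 10, so that $\alpha=\tilde O(1/\phi)$ and $\rho=n^{o(1)}/\phi$. Part (b) is then Theorem 3(a).

For (a), build a single base for $G_0$ and maintain $E\triangle E_0$. Choose $c$ so that $\phi/\log^cn\le\gamma/2$. Then $|E|\ge|E_0|/2$, and hence $|E\triangle E_0|\le\gamma|E|$. Proposition 9 applies with this base at all times. ∎

**Theorem 2.** Apply Theorem 3(a) with Lemma 11, so that $\alpha,\rho=\tilde O(\phi^{-2})$. Each call to the static router uses fresh random bits, and its input is fixed before they are drawn. It therefore fails with probability at most $n^{-C}$, whatever the adversary has seen. There are polynomially many calls. If none fails, the deterministic reduction is correct for every update sequence. ∎

**Corollary 4.** Form the *split graph* of $G$. Its vertices are the ports, each edge of $G$ joins its two ports, and the ports of each vertex are joined by a constant-degree expander. This graph has bounded degree and is an $\Omega(\phi)$-expander [CS20].

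Run Fact D on the split graph. Retire the ports that are removed or become isolated. Each deletion in $G$ becomes an update of size $\tilde O(\phi^{-2})$, after which the graph is an $\tilde\Omega(\phi)$-expander. Any matching on the unretired ports is a feasible demand set in it.

For large enough $c'$, all these updates together stay within the limit of Theorem 1(a), which gives the stated bounds. Contracting the ports of each vertex turns the maintained paths into walks in the current graph $G$, without increasing congestion or dilation. ∎
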